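\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

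\title[The Riesz theorem for Sobolev boundaries]{The F.~and M.~Riesz theorem for domains with Sobolev boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded domains in $\RR^{n+1}$, $n\ge 2$, whose boundary is locally the graph of a continuous function in $W^{1,q}$. We prove that harmonic measure and surface measure are mutually absolutely continuous on all such domains if and only if $q\ge 2$. For $p$-harmonic measure the condition $q\ge p$ is sufficient for all $1<p<\infty$, and it is necessary if $p\le n$. The main step is a bound for the logarithm of the Poisson kernel by the $p$-energy of the graph. Its constant $(p/(p-1))^{p-1}$ does not depend on the dimension and is optimal for $p\le n$.
\end{abstract}

\maketitle

\section{Introduction}

This article determines how much Sobolev regularity the boundary of a bounded domain $\Omega\subset\RR^{n+1}$ needs in order that harmonic measure $\omega$ and the $n$-dimensional Hausdorff measure $\sigma$ on $\partial\Omega$ have the same nullsets. In the plane it is enough that $\partial\Omega$ is a Jordan curve of finite length, by the theorem of F.~and M.~Riesz~\cite{RR16}. In space finite area is not enough. Ziemer~\cite{Zie74} and Wu~\cite{Wu86} found topological balls of finite surface area for which $\sigma\ll\omega$ and $\omega\ll\sigma$ fail, respectively. On the other hand, Dahlberg~\cite{Dah77} proved both relations for Lipschitz domains.

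Between finite area and Lipschitz regularity lie the domains whose boundary is locally the graph of a continuous function in $W^{1,q}$. Jerison and Kenig~\cite{JK80,JK81} studied them under the name of $L^q_1$ domains, and showed that the Rellich identity carries the relation $\omega\ll\sigma$ beyond the Lipschitz class. The converse relation $\sigma\ll\omega$ says that no part of the boundary with positive area is invisible from the inside. If $q>n$, the graph is differentiable almost everywhere. Almost every boundary point is then the vertex of an interior cone, and $\sigma\ll\omega$ follows from Dahlberg's theorem and the maximum principle.

For $2\le q\le n$, however, thin spikes can destroy all interior cones on a set of positive area, and to our knowledge it has remained open whether $\sigma\ll\omega$. The later extensions of Dahlberg's theorem by David and Jerison~\cite{DJ90}, Semmes~\cite{Sem90}, Badger~\cite{Bad12} and Akman, Bortz, Hofmann and Martell~\cite{ABHM19} do not apply, since their hypotheses produce interior cones almost everywhere. For the measure associated with a positive $p$-harmonic function, the Lipschitz case is due to Lewis and Nystr\"om~\cite{LN08}, and Akman~\cite{Akm17} showed that finite area is again insufficient.

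Our main results are the following.
\begin{enumerate}
\item[1.] If $1<p<\infty$ and $\Omega$ has $W^{1,p}$ boundary, then $p$-harmonic measure and surface measure are mutually absolutely continuous; see Theorem~\ref{thm:main}. For harmonic measure, $W^{1,2}$ boundary therefore suffices in every dimension. Regularity for the Dirichlet problem is not assumed.
\item[2.] The normalised Poisson kernel $k_\phi$ above the graph of a continuous periodic function $\phi$ of class $W^{1,p}$ satisfies
\[
 \int_{[0,1]^n}\log^+\frac1{k_\phi}\dd x\le\Bigl(\frac p{p-1}\Bigr)^{p-1}\int_{[0,1]^n}(1+|\nabla\phi|^2)^{p/2}\dd x;
\]
see Theorem~\ref{thm:entropy}. For $p\le n$ the constant is optimal; see Theorem~\ref{thm:sharp}.
\item[3.] If $p\le n$, there is a graph that is H\"older continuous with every exponent below $1$ and of class $W^{1,q}$ for every $q<p$, and on which the two measures are mutually singular; see Theorem~\ref{thm:singular} and Example~\ref{ex:bounded}.
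\item[4.] If $\phi$ is $L$-Lipschitz, then $\int k_\phi^{-\theta}\dd x\le 2$ for $\theta=\frac17(1+L^2)^{-p/2}$, in every dimension; see Corollary~\ref{cor:lip}.
\end{enumerate}
By the first and third item, the F.~and M.~Riesz theorem holds for all domains with $W^{1,q}$ boundary in $\RR^{n+1}$, $n\ge2$, exactly when $q\ge2$. The absolute continuity with respect to $\sigma$ in the first item is obtained by the argument of Jerison and Kenig, and we claim no novelty for it when $p=2$; see also~\cite{AA22} for Rellich inequalities that do not involve the Lipschitz constant. The new part is the converse, which comes from the second item. To prove that item we raise the graph until the vertical derivative of the solution reaches a prescribed level, and compare the Rellich identities of the two graphs. The examples rest on the screening effect of thin obstacles, familiar from~\cite{Wu86} and from homogenisation~\cite{CM82}.

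The paper is organised as follows. Section~\ref{sec:pre} contains definitions and two comparison principles. In Section~\ref{sec:level} we study the level sets of the solution above a periodic graph, and in Section~\ref{sec:entropy} we prove the bound for the Poisson kernel. Section~\ref{sec:main} transfers the result to general domains. Section~\ref{sec:ex} is devoted to optimality and to Lipschitz graphs.

\section{Notation and preliminaries}\label{sec:pre}

Throughout, $n\ge1$, $1<p<\infty$, $p'=p/(p-1)$ and $\kappa:=(p')^{p-1}$. Note that $1<\kappa<e$. We write $\TT=\RR^n/\ZZ^n$ and $I=(-\frac12,\frac12)^n$, and $B_R$ is the ball of radius $R$ about the origin in $\RR^n$. Lebesgue measure is denoted by $|\cdot|$. The ambient space is $\RR^n\times\RR$ or $\TT\times\RR$, with points $(x,y)$. Objects on $\TT\times\RR$ are identified with their periodic lifts.

An open set $\Omega$ has \textbf{continuous boundary} if near each boundary point, after a rigid motion, it is the set above the graph of a continuous function. It has \textbf{$W^{1,q}$ boundary} if these continuous functions can be chosen in $W^{1,q}$. For continuous $\phi\in W^{1,1}$ and Borel sets $A$ one has the area formula
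\begin{equation}\label{eq:area}
 \sigma\bigl(\{(x,\phi(x)):x\in A\}\bigr)=\int_A(1+|\nabla\phi|^2)^{1/2}\dd x .
\end{equation}
This goes back to Federer~\cite{Fed60}; see~\cite{MSZ03}, and also~\cite[Proposition~4.9]{Sau16} for the identification of Hausdorff measure and perimeter on continuous graphs.

Let $\Delta_pu=\Div(|\nabla u|^{p-2}\nabla u)$. We use the standard theory of this operator~\cite{HKM93}, and the $C^{1,\alpha}$ estimates for $p$-harmonic functions in the interior~\cite{Tol84} and up to a smooth boundary~\cite{Lie88}. In particular, if $u\ge0$ and $\Delta_pu\ge0$ weakly in the double $2Q$ of a cube $Q$ of side $r$, then
\begin{equation}\label{eq:sub}
 \operatorname*{ess\,sup}_Q u^p+\frac{r^p}{|Q|}\int_Q|\nabla u|^p\le\frac{C}{|Q|}\int_{2Q}u^p .
\end{equation}
If $u$ is positive and $p$-harmonic in the ball of radius $r$ about $X$, then
\begin{equation}\label{eq:grad}
 |\nabla u(X)|\le Cu(X)/r .
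\end{equation}
In both estimates $C=C(n,p)$.

\begin{definition}
Let $\Omega$ have continuous boundary and let $O$ be open. Then $\cP(\Omega,O)$ is the set of all $u\in W^{1,p}_{\mathrm{loc}}(O)$ that are positive and $p$-harmonic in $\Omega\cap O$ and vanish on $O\setminus\Omega$.
\end{definition}

If $f\in W^{1,p}(O)$ has compact support and vanishes a.e.\ outside $\Omega$, then $f\in W^{1,p}_0(\Omega\cap O)$. To see this, use a partition of unity and translate each piece into $\Omega$. Such an $f$ is therefore an admissible test function in $\Omega\cap O$. This yields the next two lemmas, both of a well-known type.

\begin{lemma}\label{lem:comp}
Let $u_1\in\cP(\Omega,O)$, and let $u_2\in W^{1,p}_{\mathrm{loc}}(O)$ be nonnegative in $O$ and $p$-harmonic in $\Omega\cap O$. If $u_1\le u_2$ outside a compact subset of $O$, then $u_1\le u_2$ in $O$.
\end{lemma}
\begin{proof}
Test both equations with $(u_1-u_2)^+$ and use the strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$.
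\end{proof}

\begin{lemma}\label{lem:meas}
Let $u_1,u_2\in\cP(\Omega,O)\cup\{0\}$ with $u_1\le u_2$. Then $\Delta_pu_1\le\Delta_pu_2$ as distributions in $O$.
\end{lemma}
\begin{proof}
Put $z=u_2-u_1$ and $A=|\nabla u_2|^{p-2}\nabla u_2-|\nabla u_1|^{p-2}\nabla u_1$. Let $0\le\eta\in C_c^\infty(O)$ and $t>0$. Since $\eta\min\{z/t,1\}$ is an admissible test function and $A\cdot\nabla z\ge0$,
\[
 -\int A\cdot\nabla\eta=-\int A\cdot\nabla\bigl(\eta(1-z/t)^+\bigr)\ge-\int(1-z/t)^+A\cdot\nabla\eta .
\]
The last integral tends to $0$ as $t\to0$, because $A=0$ a.e.\ on $\{z=0\}$.
\end{proof}

Taking $u_1=0$, we see that $\Delta_pu$ is a positive Radon measure on $\partial\Omega\cap O$ for every $u\in\cP(\Omega,O)$. It is called the \textbf{$p$-harmonic measure} associated with $u$. In particular, \eqref{eq:sub} applies to $u$ across the boundary.

\section{Level sets above a periodic graph}\label{sec:level}

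For $\phi\in C(\TT)$ let $\Omega_\phi=\{(x,y)\in\TT\times\RR:y>\phi(x)\}$. We set
\[
 F(\xi)=(1+|\xi|^2)^{p/2}\quad(\xi\in\RR^n)\qquad\text{and}\qquad\cE(\phi)=\int_\TT F(\nabla\phi)\dd x\quad(\phi\in W^{1,p}(\TT)).
\]

\begin{lemma}\label{lem:exist}
For every $\phi\in C(\TT)$ there is exactly one $u_\phi\in\cP(\Omega_\phi,\TT\times\RR)$ such that $u_\phi-y^+$ is bounded. If $\phi\le\psi$, then $u_\psi\le u_\phi$. In particular,
\begin{equation}\label{eq:bounds}
 (y-\max\phi)^+\le u_\phi\le(y-\min\phi)^+ .
\end{equation}
\end{lemma}
\begin{proof}
For $M>\max\phi$ solve the Dirichlet problem in $\Omega_\phi\cap\{y<M\}$ with Sobolev boundary values $(y-\max\phi)^+$, and extend the solution by $0$ below the graph. By the comparison principle these solutions satisfy~\eqref{eq:bounds}. By~\eqref{eq:sub} and the interior estimates, a subsequence converges as $M\to\infty$ to a function with the required properties. If $\phi\le\psi$ and $\delta>0$, then $u_\psi\le(1+\delta)u_\phi$ for large $|y|$, and hence everywhere by Lemma~\ref{lem:comp}. This gives both monotonicity and uniqueness.
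\end{proof}

Let $\mu_\phi=\Delta_pu_\phi$, and let $\nu_\phi$ be the image of $\mu_\phi$ under the projection onto $\TT$.

\begin{lemma}\label{lem:cont}
If $\phi_j\to\phi$ in $C(\TT)$, then $\nu_{\phi_j}\to\nu_\phi$ weakly as measures.
\end{lemma}
\begin{proof}
With $\delta_j=\|\phi_j-\phi\|_\infty$, Lemma~\ref{lem:exist} gives
\[
 u_\phi(x,y-\delta_j)\le u_{\phi_j}(x,y)\le u_\phi(x,y+\delta_j).
\]
So $u_{\phi_j}\to u_\phi$ locally uniformly off the graph of $\phi$, and by the interior estimates the same holds for the gradients. The graph is a Lebesgue nullset, and the gradients are locally bounded in $L^p$ by~\eqref{eq:sub}. Hence $|\nabla u_{\phi_j}|^{p-2}\nabla u_{\phi_j}$ converges in $L^1_{\mathrm{loc}}$, and $\mu_{\phi_j}\to\mu_\phi$ as distributions. These measures are positive and are supported in a common compact set, so the claim follows.
\end{proof}

\begin{lemma}\label{lem:smooth}
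Let $\phi\in C^\infty(\TT)$. Then $u_\phi\in C^\infty(\overline{\Omega_\phi})$ and $\inf_{\Omega_\phi}\partial_yu_\phi>0$. Moreover, $\nabla u_\phi\to(0,1)$ uniformly as $y\to\infty$.
\end{lemma}
\begin{proof}
Write $u=u_\phi$. Comparison with radial solutions in interior balls, together with~\eqref{eq:bounds}, gives $u\ge c(y-\phi)$ in $\Omega_\phi$ for some $c>0$. For $h>0$ the function $u(x,y+h)-ch$ is thus positive and $p$-harmonic in $\Omega_\phi$. Lemma~\ref{lem:comp} gives $u\le(1+\delta)(u(x,y+h)-ch)^+$ for all $\delta>0$, and so $\partial_yu\ge c$. As $u$ is of class $C^{1,\alpha}$ up to the boundary and its gradient does not vanish, it is smooth up to the boundary by Schauder theory. If $y_j\to\infty$, then $y_j^{-1}u(x_j+y_jx,y_jy)\to y$ uniformly near $(0,1)$ by~\eqref{eq:bounds}. The interior estimates now give $\nabla u(x_j,y_j)\to(0,1)$.
\end{proof}

For smooth $\phi$ we put $a_\phi(x)=\partial_yu_\phi(x,\phi(x))$, the derivative being taken from above. On the graph one has $|\nabla u_\phi|=a_\phi(1+|\nabla\phi|^2)^{1/2}$ and $\mu_\phi=|\nabla u_\phi|^{p-1}\sigma$. Therefore
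\begin{equation}\label{eq:nu}
 \dd\nu_\phi=a_\phi^{p-1}F(\nabla\phi)\dd x .
\end{equation}
We use the classical hodograph transform. By Lemma~\ref{lem:smooth}, the equation $u_\phi(x,v(x,t))=t$ defines a smooth function $v$ on $\TT\times[0,\infty)$. We write $S_t\phi=v(\cdot,t)$. Since $u_{S_t\phi}=(u_\phi-t)^+$,
\begin{equation}\label{eq:aSt}
 a_{S_t\phi}=1/\partial_tv(\cdot,t).
\end{equation}
By Lemma~\ref{lem:exist} the map $S_t$ preserves order, and it commutes with translations and with the addition of constants. Consequently it does not increase distances in the supremum norm, nor Lipschitz constants. It extends by continuity to a map on $C(\TT)$ with the same properties. Note that $S_t0=t$.

The next proposition contains the conservation of flux, the Rellich identity, and the fact that the energy of the level sets decreases.

\begin{proposition}\label{prop:ident}
Let $\phi\in C^\infty(\TT)$ with $|\nabla\phi|\le L$, and put $b(\cdot,t)=\partial_tS_t\phi$. Then
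\begin{equation}\label{eq:rellich}
 \int_\TT a_\phi^{p-1}F(\nabla\phi)\dd x=\int_\TT a_\phi^{p}F(\nabla\phi)\dd x=1 .
\end{equation}
Moreover, there is a $c=c(p,L)>0$ such that for all $h>0$
\begin{equation}\label{eq:diss}
 \cE(\phi)-\cE(S_h\phi)\ge c\int_\TT\int_0^ht\,(\partial_t\log b)^2\dd t\dd x .
\end{equation}
\end{proposition}
\begin{proof}
In this proof $\nabla$ and $\Div$ act in $x$, the function $F$ and its derivatives are evaluated at $\nabla v$, and $\ell=\partial_t\log b$. The substitution $y=v(x,t)$ turns the $p$-Dirichlet integral into $\iint F\,b^{1-p}\dd x\dd t$. So $v$ satisfies the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
 (p-1)\,\partial_t(Fb^{-p})=\Div(b^{1-p}DF).
\end{equation}
Expanding this, one obtains
\begin{equation}\label{eq:EL2}
 b\Div DF=2(p-1)DF\cdot\nabla b-p(p-1)F\ell .
\end{equation}
It follows that
\begin{equation}\label{eq:flux}
 \Div(b^{2-p}DF)=pb^{1-p}\bigl(DF\cdot\nabla b-(p-1)F\ell\bigr)=p\,\partial_t(Fb^{1-p}).
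\end{equation}
By~\eqref{eq:EL} and~\eqref{eq:flux}, the integrals of $Fb^{-p}$ and $Fb^{1-p}$ over $\TT$ do not depend on $t$. They tend to $1$ as $t\to\infty$ by Lemma~\ref{lem:smooth}. This proves~\eqref{eq:rellich}.

Let $E(t)=\cE(S_t\phi)$. Then $E'=\int_\TT DF\cdot\nabla b$. We differentiate again, integrate by parts and use~\eqref{eq:EL2} to get
\begin{align*}
 E''&=\int_\TT\bigl(D^2F[\nabla b,\nabla b]-\ell\,b\Div DF\bigr)\dd x\\
 &=\int_\TT\bigl(D^2F[\nabla b,\nabla b]-2(p-1)\ell\,DF\cdot\nabla b+p(p-1)F\ell^2\bigr)\dd x .
\end{align*}
Let $G=|\cdot|^p$ on $\RR^{n+1}$ and $P=(\nabla v,1)$. By homogeneity, $D^2G(P)P=(p-1)DG(P)$ and $DG(P)\cdot P=pG(P)$. So the last integrand equals $D^2G(P)[\Xi,\Xi]$, where $\Xi=(\nabla b,0)-\ell P$. The eigenvalues of $D^2G(P)$ are $p|P|^{p-2}$ and $p(p-1)|P|^{p-2}$. Furthermore, $1\le|P|^2\le1+L^2$, and the last component of $\Xi$ is $-\ell$. Hence $E''\ge c\int_\TT\ell^2$.

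Being convex and bounded on $[0,\infty)$, the function $E$ is nonincreasing. Now~\eqref{eq:diss} follows from $E(0)-E(h)=\int_0^htE''(t)\dd t-hE'(h)$.
\end{proof}

\section{An entropy bound for the Poisson kernel}\label{sec:entropy}

Let
\[
 g(s)=ps^{p-1}-(p-1)s^p\qquad(s\ge0).
\]
Then $g(1)=1$, the function $g$ decreases on $[1,\infty)$, and it is positive exactly on $(0,p')$. Moreover,
\begin{equation}\label{eq:gint}
 \int_0^\infty g^+(s)\,\frac{\mathrm{d}s}s=(p')^p-(p')^{p-1}=\frac\kappa{p-1}.
\end{equation}
By~\eqref{eq:rellich}, every $\chi\in C^\infty(\TT)$ and every $\lambda>0$ satisfy
\begin{equation}\label{eq:invariant}
 \int_\TT g(\lambda a_\chi)F(\nabla\chi)\dd x=g(\lambda).
\end{equation}

The following distribution inequality is the heart of the paper. One would like to apply~\eqref{eq:invariant} to $\phi$ and to a function $\psi\ge\phi$ with $\lambda a_\psi\ge1$ everywhere and $\lambda a_\psi=1$ on $\{\psi>\phi\}$. We solve a time-discrete version of this obstacle problem, so that no regularity theory for free boundaries is needed. The construction is a nonlinear relative of F.~Riesz's rising sun lemma and of Hopf's maximal ergodic lemma.

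\begin{proposition}\label{prop:dist}
Let $\phi\in C^\infty(\TT)$ and $\lambda>1$. Then
\[
 \bigl|\{\lambda a_\phi<1\}\bigr|\le\int_\TT g^+(\lambda a_\phi)F(\nabla\phi)\dd x .
\]
\end{proposition}
\begin{proof}
Write $a=a_\phi$ and $L=\|\nabla\phi\|_\infty$, and let $h>0$ be small. The constants $c,C>0$ below may depend on $\phi$ and $\lambda$, but not on $h$.

\emph{Step 1: the obstacle problem.}
The map $\psi\mapsto\max\{\phi,S_h\psi-\lambda h\}$ is continuous and order preserving on $C(\TT)$. As $\lambda>1$, it maps the set of $L$-Lipschitz functions $\psi$ with $\phi\le\psi\le\max\phi$ into itself. The iterates starting at $\phi$ increase, and so they converge uniformly to an $L$-Lipschitz function $\psi_h$ with
\[
 \psi_h=\max\{\phi,\,S_h\psi_h-\lambda h\}.
\]
Let $U_h=\{\psi_h>\phi\}$ and $\beta_h=(S_h\psi_h-\psi_h)/h$. Then $\beta_h\le\lambda$ everywhere and $\beta_h=\lambda$ on $U_h$. On $\TT\setminus U_h$ one has $\beta_h\ge(S_h\phi-\phi)/h\ge1/a-Ch$, by monotonicity and~\eqref{eq:aSt}. Hence $c\le\beta_h\le\lambda$ on $\TT$, and
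\begin{equation}\label{eq:contact}
 1\le\lambda/\beta_h\le\lambda a+Ch\qquad\text{on }\TT\setminus U_h .
\end{equation}
The Lipschitz function $z=\psi_h-S_h\psi_h+\lambda h$ satisfies $0\le z\le\lambda h$ and vanishes on the open set $U_h$. Also $\nabla\psi_h=\nabla\phi$ a.e.\ on $\TT\setminus U_h$. Therefore
\begin{equation}\label{eq:first}
\begin{split}
 \int_\TT DF(\nabla\psi_h)\cdot(\nabla\psi_h-\nabla S_h\psi_h)&=\int_\TT DF(\nabla\phi)\cdot\nabla z\\
 &=-\int_\TT z\Div\bigl(DF(\nabla\phi)\bigr)\le Ch .
\end{split}
\end{equation}

\emph{Step 2: smoothing.}
Let $\tilde\psi_h$ be a mollification of $\psi_h$ and put $\chi_h=S_h\tilde\psi_h$. Both functions are smooth and $L$-Lipschitz, and $\cE(\tilde\psi_h)\le\cE(\psi_h)$ by Jensen's inequality. As the mollification parameter tends to $0$, the function $\chi_h$ tends to $S_h\psi_h$ uniformly, so the gradients converge weak$^*$ in $L^\infty$. In view of~\eqref{eq:first} we can fix the parameter such that
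\begin{equation}\label{eq:moll}
 \Bigl\|\frac{\chi_h-\tilde\psi_h}h-\beta_h\Bigr\|_\infty\le h\qquad\text{and}\qquad\int_\TT DF(\nabla\psi_h)\cdot(\nabla\psi_h-\nabla\chi_h)\le Ch .
\end{equation}
Since $F$ is uniformly convex on $\{|\xi|\le L\}$, it follows that
\[
 \cE(\chi_h)\ge\cE(\psi_h)-Ch+c\int_\TT|\nabla\chi_h-\nabla\psi_h|^2 .
\]
Let $b(\cdot,t)=\partial_tS_t\tilde\psi_h$ and $\Theta_h=\bigl(\int_0^ht(\partial_t\log b)^2\dd t\bigr)^{1/2}$. By~\eqref{eq:diss},
\[
 \cE(\psi_h)\ge\cE(\tilde\psi_h)\ge\cE(\chi_h)+c\int_\TT\Theta_h^2 .
\]
Adding the last two estimates gives
\begin{equation}\label{eq:small}
 \int_\TT\bigl(|\nabla\chi_h-\nabla\psi_h|^2+\Theta_h^2\bigr)\le Ch .
\end{equation}

\emph{Step 3: the vertical derivative on the graph of $\chi_h$.}
By~\eqref{eq:aSt},
\[
 a_{\chi_h}(x)\,\frac{\chi_h(x)-\tilde\psi_h(x)}h=\int_0^1\frac{b(x,sh)}{b(x,h)}\dd s .
\]
The Cauchy--Schwarz inequality gives $|\log b(x,sh)-\log b(x,h)|\le\Theta_h(x)\sqrt{\log(1/s)}$. So the right hand side lies between the two numbers $\int_0^1\exp\bigl(\pm\Theta_h(x)\sqrt{\log(1/s)}\bigr)\dd s$, which tend to $1$ as $\Theta_h(x)\to0$. With~\eqref{eq:moll} and~\eqref{eq:small} we conclude that
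\begin{equation}\label{eq:inmeasure}
 a_{\chi_h}-1/\beta_h\to0\quad\text{and}\quad\nabla\chi_h-\nabla\psi_h\to0\quad\text{in measure as }h\to0 .
\end{equation}
Moreover, $\chi_h-\tilde\psi_h\ge ch$. As $\tilde\psi_h$ is $L$-Lipschitz, the graphs of these two functions have distance at least $ch$, with a smaller $c$. On the graph of $\chi_h$ the function $u_{\tilde\psi_h}$ equals $h$. So~\eqref{eq:grad} yields $a_{\chi_h}\le C$.

\emph{Step 4: conclusion.}
All four functions in~\eqref{eq:inmeasure} are bounded uniformly in $h$. Applying~\eqref{eq:invariant} to $\phi$ and to $\chi_h$, we therefore obtain
\[
 \int_\TT g(\lambda a)F(\nabla\phi)=\int_\TT g(\lambda a_{\chi_h})F(\nabla\chi_h)=\int_\TT g(\lambda/\beta_h)F(\nabla\psi_h)+o(1).
\]
On $U_h$ the last integrand is $F(\nabla\psi_h)\ge1$. Almost everywhere on $\TT\setminus U_h$ it is at least
\[
 g(\lambda a+Ch)F(\nabla\phi)\ge g(\lambda a)F(\nabla\phi)-Ch,
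\]
by~\eqref{eq:contact} and because $g$ decreases on $[1,\infty)$. Hence
\[
 |U_h|\le\int_{U_h}g(\lambda a)F(\nabla\phi)+o(1)\le\int_\TT g^+(\lambda a)F(\nabla\phi)+o(1).
\]
Finally, $\{\lambda a<1-Ch\}\subset U_h$ by~\eqref{eq:contact}. Letting $h\to0$ completes the proof.
\end{proof}

If $\mu_\phi\ll\sigma$, we call $k_\phi(x)=\frac{\mathrm{d}\mu_\phi}{\mathrm{d}\sigma}(x,\phi(x))$ the \textbf{Poisson kernel} of $\Omega_\phi$.

\begin{theorem}\label{thm:entropy}
Let $\phi\in C(\TT)\cap W^{1,p}(\TT)$. Then $\mu_\phi$ is a probability measure that is mutually absolutely continuous with $\sigma$ on the graph of $\phi$, and
\begin{equation}\label{eq:entropy}
 \int_\TT\log^+\frac1{k_\phi}\dd x\le\kappa\,\cE(\phi).
\end{equation}
Every Borel set $A\subset\TT$ with $|A|>0$ satisfies
\begin{equation}\label{eq:twosided}
 |A|\exp\Bigl(-\frac{\kappa\,\cE(\phi)}{|A|}\Bigr)\le\nu_\phi(A)\le\Bigl(\int_AF(\nabla\phi)\dd x\Bigr)^{1/p}.
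\end{equation}
\end{theorem}
\begin{proof}
Let $\phi_j$ be mollifications of $\phi$ that converge to $\phi$ uniformly and in $W^{1,p}$. Put $F_j=F(\nabla\phi_j)$ and $w_j=a_{\phi_j}^{p-1}$. Then $F_j\to F(\nabla\phi)$ in $L^1$. By Proposition~\ref{prop:dist}, Fubini's theorem and~\eqref{eq:gint},
\begin{equation}\label{eq:entj}
 \int_\TT\log^+\frac1{w_j}=(p-1)\int_1^\infty\bigl|\{\lambda a_{\phi_j}<1\}\bigr|\,\frac{\mathrm{d}\lambda}\lambda\le\kappa\,\cE(\phi_j).
\end{equation}
By~\eqref{eq:nu} and~\eqref{eq:rellich}, $\nu_{\phi_j}$ is a probability measure with density $w_jF_j$. H\"older's inequality and~\eqref{eq:rellich} give
\[
 \int_Aw_jF_j\le\Bigl(\int_\TT a_{\phi_j}^pF_j\Bigr)^{1/p'}\Bigl(\int_AF_j\Bigr)^{1/p}=\Bigl(\int_AF_j\Bigr)^{1/p}.
\]
So the densities are uniformly integrable. By Lemma~\ref{lem:cont} and the Dunford--Pettis theorem they converge weakly in $L^1$ to a density of $\nu_\phi$, which we write as $wF(\nabla\phi)$. This proves the upper bound in~\eqref{eq:twosided}. By~\eqref{eq:area} it also shows that $\mu_\phi\ll\sigma$, with
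\[
 k_\phi=w\,(1+|\nabla\phi|^2)^{(p-1)/2}\ge w .
\]

The functions $1/F_j$ are bounded by $1$ and converge in measure to $1/F(\nabla\phi)$. Together with the uniform integrability, this implies that $w_j\to w$ weakly in $L^1$. The function $s\mapsto\log^+(1/s)$, with value $\infty$ at $0$, is nonnegative, convex and lower semicontinuous on $[0,\infty)$. By the lemmas of Mazur and Fatou, \eqref{eq:entj} passes to the limit:
\[
 \int_\TT\log^+\frac1w\le\kappa\,\cE(\phi).
\]
This gives~\eqref{eq:entropy}. In particular $k_\phi>0$ a.e., so that $\sigma\ll\mu_\phi$ by~\eqref{eq:area}. The lower bound in~\eqref{eq:twosided} follows from $\nu_\phi(A)\ge\int_Aw$ and Jensen's inequality.
\end{proof}

\section{Mutual absolute continuity on domains with Sobolev boundary}\label{sec:main}

To localise Theorem~\ref{thm:entropy} we enclose a piece of the boundary between two periodic graphs. This does not require a boundary Harnack principle.

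\begin{theorem}\label{thm:main}
Let $n\ge1$ and $1<p<\infty$. Let $\Omega\subset\RR^{n+1}$ be open with $W^{1,p}$ boundary, let $O$ be open and let $u\in\cP(\Omega,O)$. Then the $p$-harmonic measure $\Delta_pu$ and $\sigma$ are mutually absolutely continuous on $\partial\Omega\cap O$.
\end{theorem}
\begin{proof}
It suffices to prove this near a given point of $\partial\Omega\cap O$, which we take to be the origin. After a rotation and a dilation there is a cylinder $\cC=I\times(-M,M)$ with $\overline{\cC}\subset O$ such that, in a neighbourhood of $\overline{\cC}$, the set $\Omega$ is the set above the graph of a continuous $\phi\in W^{1,p}$ with $|\phi|<M/2$.

Choose $\eta\in C_c^\infty(I)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/4}$. The functions
\[
 \phi_\pm=\eta\phi\pm(1-\eta)M/2
\]
extend periodically to elements of $C(\TT)\cap W^{1,p}(\TT)$. One has $\phi_-\le\phi\le\phi_+$ on $\overline I$, with strict inequalities near $\partial I$. So $\partial\cC\cap\overline{\Omega_{\phi_+}}$ is a compact subset of $\Omega\cap O$, and $\partial\cC\cap\overline\Omega$ is a compact subset of $\Omega_{\phi_-}$. Also $u$ is bounded on $\cC$ by~\eqref{eq:sub}. Hence there is an $\eps>0$ such that
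\[
 \eps u_{\phi_+}\le u\le\eps^{-1}u_{\phi_-}
\]
in $\cC$ outside a compact subset. By Lemma~\ref{lem:comp} these inequalities hold throughout $\cC$. In $B_{1/4}\times(-M,M)$ the three domains coincide, and there Lemma~\ref{lem:meas} gives
\[
 \eps^{p-1}\mu_{\phi_+}\le\Delta_pu\le\eps^{1-p}\mu_{\phi_-}.
\]
The claim now follows from Theorem~\ref{thm:entropy}.
\end{proof}

Let $p=2$, and let $G$ be the Green function of a bounded domain $\Omega$ with pole $X$, extended by $0$. It is standard that $G\in W^{1,2}_{\mathrm{loc}}(\RR^{n+1}\setminus\{X\})$ and $\Delta G=\omega-\delta_X$, where $\omega$ is harmonic measure with pole $X$; see for instance~\cite{PT25}. So Theorem~\ref{thm:main} with $O=\RR^{n+1}\setminus\{X\}$ has the following consequence.

\begin{corollary}\label{cor:harm}
On every bounded domain in $\RR^{n+1}$ with $W^{1,2}$ boundary, harmonic measure and surface measure are mutually absolutely continuous.
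\end{corollary}

\section{Examples and applications}\label{sec:ex}

We now show that the exponent in Theorem~\ref{thm:main} and the constant in~\eqref{eq:entropy} are optimal if $p\le n$. Both constructions use thin spikes with the following profile.

\begin{lemma}\label{lem:spike}
Let $1<p\le n$ and $0<R<\frac14$. There is a Lipschitz function $\zeta\colon I\to[0,1]$, equal to $1$ near $0$ and to $0$ outside $B_R$, such that $c_R:=\int_I|\nabla\zeta|^p\le R$ and the following hold.
\begin{enumerate}
\item[(a)] One has $\int_If(\zeta)|\nabla\zeta|^p=c_R\int_0^1f$ for all Borel functions $f\ge0$.
\item[(b)] If $0<m\le1$ and $z\in W^{1,p}(I)$ vanishes a.e.\ on $\{\zeta\ge m\}$, then
\[
 c_R^{1/p}\|z\|_{L^p(I)}\le m^{1/p'}\|\nabla z\|_{L^p(B_R)}+R\,\|\nabla z\|_{L^p(I)} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z_R$ denote the mean of $z$ over $\partial B_R$. There is a $K_R$ such that $\|z-z_R\|_{L^p(I)}\le K_R\|\nabla z\|_{L^p(I)}$ for all $z\in W^{1,p}(I)$. Let $\zeta$ be the radial $p$-capacitary potential of $\overline{B_r}$ in $B_R$. Since $p\le n$, its energy $c_R$ tends to $0$ as $r\to0$. We fix $r$ such that $c_R\le R$ and $K_Rc_R^{1/p}\le R$.

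The flux of $|\nabla\zeta|^{p-2}\nabla\zeta$ is the same through all level sets, so (a) follows from the coarea formula. The function $\min\{\zeta/m,1\}$ is the capacitary potential of the ball $\{\zeta\ge m\}$ in $B_R$, and its energy is $c_Rm^{1-p}$. Averaging over spheres does not increase the energy of $z$. Hence $c_Rm^{1-p}|z_R|^p\le\int_{B_R}|\nabla z|^p$, and (b) follows.
\end{proof}

We regard $\zeta$ as a function on $\TT$. Let $\mathcal X$ be the Fr\'echet space
\[
 \mathcal X=\bigcap_{0<\beta<1}C^{0,\beta}(\TT)\cap\bigcap_{1\le q<p}W^{1,q}(\TT).
\]
Mollification shows that $C^\infty(\TT)$ is dense in $\mathcal X$.

\begin{theorem}\label{thm:singular}
Let $1<p\le n$. For all $\phi$ in a dense $G_\delta$ subset of $\mathcal X$, the measures $\mu_\phi$ and $\sigma$ are mutually singular.
\end{theorem}
\begin{proof}
Let $\mathcal G_\eps$ be the set of all $\phi\in\mathcal X$ for which there is an open $A\subset\TT$ with $|A|<\eps$ and $\nu_\phi(\TT\setminus A)<\eps$. This set is open by Lemma~\ref{lem:cont}. If $\phi\in\bigcap_j\mathcal G_{2^{-j}}$, then $\nu_\phi$ is singular by the Borel--Cantelli lemma, and so $\mu_\phi\perp\sigma$ by~\eqref{eq:area}. By Baire's theorem it remains to approximate a given smooth $\phi$ by elements of $\mathcal G_\eps$.

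We choose first $\tau\ge1$ large, then $R$ small, and then $N\in\NN$ large. Put
\[
 H=(\tau/c_R)^{1/p},\qquad h=H/N,\qquad\psi(x)=\phi(x)+h\zeta(Nx).
\]
By H\"older's inequality, $\|\nabla(\psi-\phi)\|_q\le\tau^{1/p}|B_R|^{1/q-1/p}$ for $q<p$. The Lipschitz constant of $\psi-\phi$ does not depend on $N$, while its supremum tends to $0$ as $N\to\infty$. So for every $\tau$ we can place $\psi$ in a prescribed neighbourhood of $\phi$ in $\mathcal X$.

In the rest of the proof, constants depend only on $\phi$, $n$ and $p$. By Lemma~\ref{lem:smooth}, $u_\phi$ is comparable to $(y-\phi)^+$. Let $Q$ be a cube of side $\rho h$ centred on the graph of $\phi+h/2$, where the constant $\rho>0$ is so small that $4Q\subset\{\phi<y<\phi+h\}$. Then $u_\psi\le u_\phi\le Ch$ on $4Q$, and~\eqref{eq:sub} gives $\int_{2Q}|\nabla u_\psi|^p\le C|Q|$.

For small $R$ one has $\rho H\ge2$. Each horizontal slice of $Q$ is then covered by cells $N^{-1}(j+\overline I)$, $j\in\ZZ^n$, that lie in the corresponding slice of $2Q$. In each of these cells $u_\psi$ vanishes where $\zeta(Nx)=1$. We apply Lemma~\ref{lem:spike}(b) with $m=1$ in every cell, after scaling, and obtain
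\[
 \int_Qu_\psi^p\le\frac{2^p}{c_RN^p}\int_{2Q}|\nabla u_\psi|^p\le\frac{Ch^p}\tau|Q| .
\]
By~\eqref{eq:sub} it follows that $u_\psi\le C\tau^{-1/p}u_\phi$ near the graph of $\phi+h/2$. By Lemma~\ref{lem:comp} the same holds below that graph.

Let $A=\{x\in\TT:\dist(Nx,\ZZ^n)<2R\}$. In a neighbourhood of $\TT\setminus A$ one has $\psi=\phi$. So Lemma~\ref{lem:meas} yields $\nu_\psi(\TT\setminus A)\le C\tau^{-1/p'}$. As $|A|=|B_{2R}|$, we have $\psi\in\mathcal G_\eps$ for large $\tau$ and small $R$.
\end{proof}

\begin{example}\label{ex:bounded}
Let $p=2\le n$ and take $\phi$ as in Theorem~\ref{thm:singular}, normalised by $\max\phi=0$. Let $D\subset\{y>0\}$ be a bounded, smooth, convex domain in $\RR^{n+1}$ whose boundary contains $B_3\times\{0\}$. Choose $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$, and put
\[
 \Omega=D\cup\{(x,y):x\in B_2,\ \eta(x)\phi(x)<y\le0\}.
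\]
This bounded domain has $W^{1,q}$ boundary for all $q<2$, and its boundary is H\"older continuous with every exponent below $1$. Let $\Gamma$ be the graph of $\phi$ over $B_1$.

Since $\Omega\subset\Omega_\phi$, Lemma~\ref{lem:comp} shows that the Green function of $\Omega$ satisfies $G\le Cu_\phi$ away from its pole. By Lemma~\ref{lem:meas}, $\omega\le C\mu_\phi$ on $\Gamma$, so $\omega\perp\sigma$ on $\Gamma$. Moreover, $\omega(\Gamma)>0$. Otherwise $G$ would be harmonic in a ball centred on $\Gamma$, zero on an open part of this ball and positive on another. Thus neither $\omega\ll\sigma$ nor $\sigma\ll\omega$ holds, and the exponent in Corollary~\ref{cor:harm} cannot be lowered.
\end{example}

\begin{theorem}\label{thm:sharp}
Let $1<p\le n$. Then $\kappa$ cannot be replaced by a smaller constant in~\eqref{eq:entropy}, even for Lipschitz functions $\phi$.
\end{theorem}
\begin{proof}
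Fix $\alpha\in(1,2)$ and $\delta\in(0,\frac13)$. Put $\tau=(p-1)(\alpha-1)\alpha^{p-1}$ and
\[
 H=(\tau/c_R)^{1/p},\qquad\phi=H\max\{\zeta^{1/p'},\delta\}.
\]
We let $R\to0$, so that $H\to\infty$. Lemma~\ref{lem:spike}(a) gives $\int_\TT|\nabla\phi|^p=\frac\tau\kappa\log\frac1\delta$. Since $\nabla\phi=0$ outside $B_R$, Minkowski's inequality yields
\begin{equation}\label{eq:Ephi}
 \cE(\phi)\le1+\frac\tau\kappa\log\frac1\delta+o(1).
\end{equation}

We compare $u_\phi$ with the solution of a one-dimensional problem. Define $U(s)=s^\alpha$ and $V(s)=\tau s^{-p}$ for $s\in[\delta,1]$, and $U(s)=1+\alpha(s-1)$ and $V(s)=0$ for $s\in(1,2]$. Then $U\in C^1$ and $((U')^{p-1})'=VU^{p-1}$. So $U$ is the unique minimiser, for its boundary values, of the strictly convex functional
\[
 J(f)=\int_\delta^2\bigl(|f'|^p+V|f|^p\bigr)\dd s .
\]
For functions $Z$ on $\Sigma=\TT\times(\delta,2)$ let
\[
 J_R(Z)=\int_\Sigma\bigl(H^2|\nabla_xZ|^2+|\partial_sZ|^2\bigr)^{p/2}\dd x\dd s .
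\]
Put $\gamma(s)=s^{-p'}$ for $s\le1$ and $\gamma(s)=(1-(s-1)/R)^+$ for $s\ge1$, and let
\[
 W(x,s)=U(s)\bigl(1-\gamma(s)\zeta(x)\bigr)^+ .
\]
Then $W$ vanishes on $\Sigma\setminus D$, where $D=\{\phi/H<s<2\}$, and $W=U$ for $x\notin B_R$. By Lemma~\ref{lem:spike}(a), the integral $\int_\TT|H\nabla_xW|^p\dd x$ equals $VU^p$ for $s\le1$. It is bounded for $1<s<1+R$ and vanishes for larger $s$. Also
\[
 \int_{B_R\times(\delta,2)}|\partial_sW|^p\le C_\delta|B_R|(1+R^{1-p})\to0 .
\]
Hence $J_R(W)\le J(U)+o(1)$ by Minkowski's inequality.

Let $Z\ge0$ minimise $J_R$ in $W+W_0^{1,p}(D)$. Then $HZ(x,y/H)$ is $p$-harmonic in $\Omega_\phi\cap\{y<2H\}$. On $\{y=2H\}$ it equals $(1+\alpha)H$, which exceeds $u_\phi$ there by~\eqref{eq:bounds}. By comparison,
\begin{equation}\label{eq:uZ}
 u_\phi(x,Hs)\le HZ(x,s)\qquad\text{in }\Sigma .
\end{equation}

We claim that $Z\to U$ in $L^p(\Sigma)$. Let $f_R(s)$ be the mean of $Z(\cdot,s)$ over $\TT\setminus B_R$. It has the same boundary values as $U$, and by Jensen's inequality
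\[
 (1-|B_R|)\int_\delta^2|f_R'|^p\le\int_{(\TT\setminus B_R)\times(\delta,2)}|\partial_sZ|^p .
\]
For a.e.\ $s\in(\delta,1)$ the function $Z(\cdot,s)$ vanishes on $\{\zeta\ge s^{p'}\}$. So Lemma~\ref{lem:spike}(b), multiplied by $H/s$, gives
\[
 \bigl((1-|B_R|)V(s)\bigr)^{1/p}f_R(s)\le\|H\nabla_xZ(\cdot,s)\|_{L^p(B_R)}+\frac R\delta\|H\nabla_xZ(\cdot,s)\|_{L^p(\TT)} .
\]
As $J_R(Z)$ stays bounded, these two estimates imply that
\[
 J(f_R)\le J_R(Z)+o(1)\le J(U)+o(1).
\]
By weak compactness and the uniqueness of the minimiser, $f_R\to U$ uniformly. Since $\|\nabla_xZ\|_{L^p(\Sigma)}=O(1/H)$, the Poincar\'e inequality on $\TT$ proves the claim.

By the claim and~\eqref{eq:uZ}, the mean of $u_\phi^p$ over $\TT\times(\delta H,3\delta H)$ is at most $(10H\delta^\alpha)^p$ for small $R$. We may assume that $\delta H\ge1$. Then~\eqref{eq:sub} and periodicity give $u_\phi\le CH\delta^\alpha$ near $\{y=2\delta H\}$, with $C=C(n,p)$. By Lemma~\ref{lem:comp},
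\[
 u_\phi\le C\delta^{\alpha-1}(y-\delta H)^+\qquad\text{for }y<2\delta H .
\]
Outside $\overline{B_R}$ one has $\phi=\delta H$, so there $k_\phi\le(C\delta^{\alpha-1})^{p-1}$ by Lemma~\ref{lem:meas}. With~\eqref{eq:Ephi} we obtain
\[
 \liminf_{R\to0}\frac1{\cE(\phi)}\int_\TT\log^+\frac1{k_\phi}\ge\frac{(p-1)\bigl((\alpha-1)\log\frac1\delta-\log C\bigr)}{1+\frac\tau\kappa\log\frac1\delta}.
\]
The right hand side tends to $\kappa\alpha^{1-p}$ as $\delta\to0$. It remains to let $\alpha\to1$.
\end{proof}

\begin{remark}
The number $p\kappa=p^p/(p-1)^{p-1}$ is the best constant in Maz$'$ya's capacitary strong type inequality~\cite[Section~2.3]{Maz11}, and the spike $\zeta^{1/p'}$ above is modelled on the almost extremal functions of that inequality. For $p>n$ we make no claim of optimality. For instance, if $n=1$ and $p=2$, then $W^{1,1}$ boundary already suffices by~\cite{RR16}.
\end{remark}

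We end with an application to Lipschitz graphs. For these, some negative power of the Poisson kernel is integrable by~\cite{Dah77,LN08}. Proposition~\ref{prop:dist} provides an explicit exponent that is independent of the dimension.

\begin{corollary}\label{cor:lip}
Let $n\ge1$ and $1<p<\infty$. Let $\phi\colon\TT\to\RR$ be $L$-Lipschitz and $\theta=\frac17(1+L^2)^{-p/2}$. Then $\int_\TT k_\phi^{-\theta}\dd x\le2$.
\end{corollary}
\begin{proof}
Suppose first that $\phi$ is smooth. Put $r=(p-1)\theta$ and $Y=\int_\TT\max\{1,1/a_\phi\}^r<\infty$. If $g(\lambda a_\phi)>0$, then $\lambda<p'/a_\phi$. So Proposition~\ref{prop:dist} and~\eqref{eq:gint} give
\[
 Y=1+r\int_1^\infty\lambda^r\bigl|\{\lambda a_\phi<1\}\bigr|\,\frac{\mathrm{d}\lambda}\lambda\le1+r(p')^r(1+L^2)^{p/2}\frac\kappa{p-1}\,Y=1+\frac{\kappa^{1+\theta}}7\,Y .
\]
Since $\kappa^{1+\theta}<e^{8/7}<\frac72$, we get $Y\le2$. For general $\phi$, this shows that the functions $w_j$ in the proof of Theorem~\ref{thm:entropy} satisfy $\int_\TT w_j^{-\theta}\le2$. As $s\mapsto s^{-\theta}$ is convex, the bound passes to their weak limit $w$, and $k_\phi\ge w$.
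\end{proof}

\end{document}
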